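\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Quasi-invariance and stochastic quantisation of the critical Ising field and other conformal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Critical ferromagnets are expected to converge to conformally covariant random distributions. We determine when the law of such a field is quasi-invariant under a translation, and whether it can be the equilibrium of a Langevin equation driven by white noise. Under ergodicity and a moment bound satisfied by Ising ferromagnets, the field is the sum of a Gaussian field and an independent rigid field, and one sample determines both summands. If the Gaussian summand is present, its Cameron--Martin space is exactly the set of admissible translations. If it is absent, every non-zero translate is singular. Every reversible Langevin dynamics leaves the rigid summand frozen, so an ergodic one exists only if the field is Gaussian. For the critical planar Ising magnetisation field the Gaussian summand vanishes. Its law is therefore singular, on every open set, to all of its non-zero translates, and it has no non-trivial reversible Langevin dynamics. We also find the sharp threshold for detecting a translation of this field through white noise.
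\end{abstract}

\section{Introduction}
Camia, Garban and Newman (2015) proved that the magnetisation of the critical planar Ising model converges to a random distribution with covariance $|x-y|^{-1/4}$. There is also a Gaussian field with this covariance, and it has the same M\"obius symmetry. Suppose that a faint smooth bump is added to one sample of each. In the Gaussian case no procedure can decide with certainty whether the bump is there. We show that in the Ising case the bump can be recovered exactly, from the field in any neighbourhood of its support. The same mechanism prevents the Ising field from being the equilibrium of a reversible equation with additive white noise, however its drift is renormalised.

These are instances of two standard questions about a Euclidean field. The first asks which translations preserve its null sets. The second, the problem of stochastic quantisation (Parisi and Wu, 1981), asks for a Langevin dynamics for which its law is reversible. Closability of the gradient form links the two (Albeverio and R\"ockner, 1990). Both have positive answers for $P(\phi)_2$ fields (Fr\"ohlich, 1977; Da Prato and Debussche, 2003). They come apart for $\Phi^4_3$, which is singular to the free field (Barashkov and Gubinelli, 2021) and to its own smooth translates (Hairer, 2022), yet has a reversible Langevin dynamics (Hairer, 2014; Zhu and Zhu, 2018).

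All of these models are asymptotically Gaussian at small scales, and their analysis depends on that fact. A critical scaling limit is equally far from Gaussian at every scale. For the planar Ising model, singularity is known under a random external field (Bowditch and Sun, 2022) and under a near-critical change of temperature (Garban and Kupiainen, 2025). These perturb the Hamiltonian and do not translate the field. The closest phenomenon occurs for the Rosenblatt process, which is reproduced by its own quadratic variations (Tudor and Viens, 2009) and whose drift is identified by one path (\v Coupek, K\v r\'i\v z and Maslowski, 2025). Those results use a Wiener chaos representation. For interacting conformal fields both questions have, to our knowledge, remained unanswered, including for the Ising field. We have not seen either recorded as a formal conjecture.

We answer both for every symmetric, ergodic, M\"obius covariant field whose moments are bounded by sums over pairings. Such a field splits into independent Gaussian and rigid parts (Theorem~\ref{thm:split}). A translate is always equivalent or singular, and the Gaussian part decides which (Theorem~\ref{thm:shift}). A Langevin dynamics can move only the Gaussian part (Theorem~\ref{thm:dyn}). For the planar Ising field we verify the hypotheses and show that the Gaussian part is zero (Theorem~\ref{thm:ising}).

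The proofs compare two coefficients of a local polynomial in the field: its mean response to a constant shift, and its correlation with the field far away. A difference between them produces a fine-scale statistic that sees the field but ignores an added function. After all such statistics have been projected out, the two coefficients are proportional. M\"obius covariance then moves the distant point to an arbitrary position, and the proportionality becomes the Gaussian integration by parts formula.

\section{Setup}
\subsection{Conformal fields}
Fix $d\ge1$ and $0<\Delta<d/2$, and put $p=d/\Delta$. Distances on the unit sphere $\Sd$ are chordal. Write
\[
G(x,y)=|x-y|^{-2\Delta},\qquad Gf=\int G(\cdot,y)f(y)\dd y,\qquad G(f,g)=\langle f,Gg\rangle .
\]
The operator $G$ is compact and strictly positive on $L^2(\Sd)$. The Hardy--Littlewood--Sobolev inequality (Lieb and Loss, 2001) states that
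\begin{equation}\label{eq:hls}
G(f,f)\le C\|f\|_{p/(p-1)}^2 ,
\end{equation}
both on $\Sd$ and on $\R^d$. A conformal map $\psi$ with stretching factor $|\psi'|$ acts on distributions by $\psi^*\omega=|\psi'|^{\Delta}\,\omega\circ\psi$. We write $\psi_*$ for the transposed action on test functions.

Let $\pi:\R^d\to\Sd\setminus\{N\}$ be inverse stereographic projection with pole $N$, so that $|\pi'(y)|=2/(1+|y|^2)$. The \emph{flat version} of a field $\Phi$ on $\Sd$ is $\pi^*\Phi$. Passing to it preserves the formula for $G$ and the space $L^p$, and we denote both versions by $\Phi$.

\begin{assumption}[Conformal field with a pairing bound]\label{ass}
The random distribution $\Phi$ on $\Sd$, with law $\mu$, satisfies:
\begin{itemize}
\item[(A1)] $\E\Phi(f)\Phi(g)=G(f,g)$, and $-\Phi$ and $\psi^*\Phi$ have law $\mu$ for every M\"obius map $\psi$;
\item[(A2)] for some $C$, all $n$ and all test functions,
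\[
\Bigl|\E\prod_{i=1}^{2n}\Phi(f_i)\Bigr|\le C^n\sum_{\mathrm{pairings}}\ \prod_{\{i,j\}}G(|f_i|,|f_j|);
\]
\item[(A3)] the flat version is ergodic under translations of $\R^d$.
\end{itemize}
\end{assumption}

For limits of zero-field Ising ferromagnets, (A2) with $C=1$ is the Gaussian inequality of Newman (1975). It gives all exponential moments. It also shows that $\Phi(f_n)\to\Phi(f)$ in every $L^q(\mu)$, $q<\infty$, whenever the $f_n$ are uniformly bounded and $G(f_n-f,f_n-f)\to0$. In particular, the flat version determines the spherical one. We assume neither reflection positivity nor a Markov property.

\subsection{Translations and Langevin dynamics}\label{sec:defs}
For a distribution $h$, let $\mu_h$ be the law of $\Phi+h$. Let $\mathbb H$ be the set of $h$ for which $|h(f)|\le C_hG(f,f)^{1/2}$ for all test functions $f$. This is the Cameron--Martin space of the Gaussian field with covariance $G$. By \eqref{eq:hls} it is contained in $L^p$.

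A \emph{Langevin dynamics} for $\Phi$ is a stationary reversible Markov process $(\Phi_t)_{t\ge0}$, whose one-time law is that of the flat field, such that for every $f\in C_c^\infty(\R^d)$
\begin{equation}\label{eq:langevin}
\Phi_t(f)-\Phi_0(f)=M_t(f)+B_t(f),\qquad
\langle M(f)\rangle_t\le Kt\|f\|_2^2,\qquad
\E B_t(f)^2=o(t)\ \ (t\to0).
\end{equation}
Here $K$ is a constant, and $M(f)$ is a continuous martingale in a filtration to which the process is adapted. It starts from zero and is linear in $f$.

The definition is deliberately broad. It includes every reversible Markov solution of
\[
\dd\Phi_t=b(\Phi_t)\dd t+\sqrt2\,\dd W_t
\]
with space-time white noise and $b(\Phi)(f)\in L^2(\mu)$. It allows coloured or state-dependent noise with bounded covariance operator. It also allows drifts that exist only as additive functionals of zero energy, as in the Dirichlet form description of $\Phi^4_3$. No uniformity in $f$ is required of the drift.

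\subsection{Rigid random variables}
A \emph{cylinder function} has the form $F(\omega)=u\{\omega(f_1),\ldots,\omega(f_n)\}$, where $f_i\in C^\infty(\Sd)$, $u\in C^1$, and $u$ and $\nabla u$ grow at most polynomially. Its gradient is $DF=\sum_i(\partial_iu)f_i$.

Call $Z\in L^2(\mu)$ \emph{rigid} if, for every finite set $H\subset L^p(\Sd)$ containing $0$, there are cylinder functions $F_n$ with
\begin{equation}\label{eq:rigid}
\E\{F_n(\Phi+h)-Z\}^2\to0\quad(h\in H),\qquad \E\|DF_n(\Phi)\|^2_{L^2(\Sd)}\to0 .
\end{equation}
A rigid variable can thus be computed from the field by a procedure that an added function does not disturb. The rigid variables form a closed subspace $\mathcal N$ of $L^2(\mu)$. Define
\begin{equation}\label{eq:RX}
R(f)=\operatorname{proj}_{\mathcal N}\Phi(f),\qquad X(f)=\Phi(f)-R(f).
\end{equation}
Both are linear and continuous in $f$, so they have versions that are random distributions. By construction they are measurable functions of $\Phi$.

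\section{Cameron--Martin Directions}
\subsection{The Gaussian part}
Nothing in \eqref{eq:RX} refers to Gaussian laws. The first result is that the remainder $X$ is nevertheless Gaussian. The Appendix contains all proofs.

\begin{theorem}[Splitting]\label{thm:split}
Under Assumption~\ref{ass} there is $\theta\in[0,1]$ such that:
\begin{enumerate}
\item[(i)] $X$ is a centred Gaussian field with covariance $\theta G$, independent of $R$;
\item[(ii)] if $\Phi=R'+X'$ on some probability space, with $X'$ a centred Gaussian field of covariance $\theta'G$ independent of $R'$, then $\theta'\le\theta$, and equality forces $X'=X$ almost surely.
\end{enumerate}
\end{theorem}

We call $\theta$ the \emph{Gaussian fraction} of the field. By (ii) it can be read from the characteristic functional, and it equals one exactly when $\Phi$ is Gaussian. Part (ii) also says that the largest Gaussian summand of this form can be extracted from a single sample, although its covariance is proportional to that of the other summand.

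\subsection{Which translations are admissible?}
\begin{theorem}[Dichotomy for translations]\label{thm:shift}
Let Assumption~\ref{ass} hold and let $h$ be a non-zero distribution on $\Sd$. If $\theta>0$ and $h\in\mathbb H$, then $\mu_h$ and $\mu$ are equivalent. In every other case they are mutually singular.
\end{theorem}

A field in this class can therefore be quasi-invariant only by containing an independent Gaussian field. A single tail estimate can exclude this. Independence and Jensen's inequality give
\[
\log\E e^{t\Phi(f)}\ge\tfrac12\theta t^2G(f,f).
\]
If the left side is $o(t^2)$ as $t\to\infty$ for one $f\ne0$, then every non-zero translate is singular.

\subsection{Where rigidity comes from}\label{sec:local}
We work with the flat version. For $\varphi\in C_c^\infty(\R^d)$ put
\[
\varphi_{x,\eps}(y)=\eps^{-d}\varphi\{(y-x)/\eps\},\qquad \omega^{x,\eps}(\varphi)=\eps^{\Delta}\omega(\varphi_{x,\eps}).
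\]
The magnified field $\Phi^{x,\eps}$ has the same law as $\Phi$. An \emph{odd local polynomial} $P$ is a linear combination of monomials of odd degree in $\omega(\varphi_1),\ldots,\omega(\varphi_m)$. Its mean response to a constant shift, and its average at scale $\eps$ against $f\in C_c^\infty(\R^d)$, are
\begin{equation}\label{eq:W}
c(P)=\sum_i\E\,\partial_iP(\Phi)\int\varphi_i,\qquad
W_\eps(\omega)=\eps^{-\Delta}\int f(x)P(\omega^{x,\eps})\dd x .
\end{equation}
Adding $h$ to the field changes $W_\eps$ by $c(P)\int fh$ in the limit, and limits of averages with $c(P)=0$ are rigid (Proposition~\ref{prop:local}).

For a Gaussian field these limits vanish, because $W_\eps(\Phi)\to c(P)\Phi(f)$. This is the reduction principle of Dobrushin and Major (1979). Theorem~\ref{thm:split} can be viewed as its converse: the part of a conformal field that such averages fail to see must be Gaussian. An earlier result of a similar shape, for Wightman fields and by different methods, is the decoupling of massless free fields in dilation invariant theories (Buchholz and Fredenhagen, 1977).

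\section{Stochastic Quantisation}
Singularity of all smooth translates does not by itself exclude a Langevin dynamics, as $\Phi^4_3$ shows. Here the obstruction is the second condition in \eqref{eq:rigid}.

\begin{theorem}[Frozen dynamics]\label{thm:dyn}
Let Assumption~\ref{ass} hold, let $(\Phi_t)$ be a Langevin dynamics for $\Phi$, and let $R_t$ be the rigid part of $\Phi_t$. Then $R_t=R_0$ almost surely for each $t$. Consequently the dynamics can be ergodic only if $\Phi$ is Gaussian. If $\theta=0$, then $\Phi_t=\Phi_0$ almost surely for each $t$.
\end{theorem}

When $\theta=0$, the closure of the graph of $D$ contains both $(\Phi(f),f)$ and $(\Phi(f),0)$. The form $\E\|DF\|^2$ is then not closable.

The theorem agrees with a prediction of dynamic scaling. A scale invariant equation with additive white noise would have dynamic exponent $d-2\Delta$, whereas a larger exponent is expected at an interacting fixed point (Hohenberg and Halperin, 1977). For the planar Ising model $d-2\Delta=7/4$, and Masaoka, Soejima and Watanabe (2025) proved that the exponent of local lattice dynamics is at least $2$. Theorem~\ref{thm:dyn} concerns the continuum law itself, and assumes neither locality nor scale invariance of the drift.

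\section{Example: The Critical Planar Ising Field}
Let $d=2$ and $\Delta=1/8$, and let $\sigma$ be the critical Ising model on $a\mathbb Z^2$. We use three published results.

First, $a^{15/8}\sum_x\sigma_x\delta_x$ converges in law as $a\to0$ (Camia, Garban and Newman, 2015). Second, after a choice of normalising constant, the rescaled even spin correlations converge at distinct points to
\begin{equation}\label{eq:chi}
S(z_1,\ldots,z_{2n})=\Bigl(2^{-n}\sum_{s\in\{\pm1\}^{2n}:\ \sum s_i=0}\ \prod_{i<j}|z_i-z_j|^{s_is_j/2}\Bigr)^{1/2}
\end{equation}
(Chelkak, Hongler and Izyurov, 2015), and the odd ones vanish. Third, each lattice correlation is at most the sum over pairings of products of two-point functions (Newman, 1975).

The last bound passes to $S$ and justifies dominated convergence of moments. The normalised limit $\Phi$ therefore has moments $\int S\prod_if_i(z_i)\dd z_i$. Proposition~\ref{prop:cube} shows that it satisfies Assumption~\ref{ass}.

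\begin{theorem}[The Ising field is rigid]\label{thm:ising}
Let $\Phi$ be the critical Ising magnetisation field and $U\subseteq\R^2$ a non-empty open set.
\begin{enumerate}
\item[(i)] The law of $\Phi|_U$ is carried by a Borel set in which no two distinct elements differ by a function in $L^3_{\rm loc}(U)$.
\item[(ii)] For every non-zero distribution $h$ on $U$, the laws of $\Phi|_U$ and $\Phi|_U+h$ are mutually singular.
\item[(iii)] The Gaussian fraction is zero, and every Langevin dynamics for $\Phi$ satisfies $\Phi_t=\Phi_0$ almost surely for each $t$.
\item[(iv)] If $Z$ is an independent centred Gaussian field with covariance $G$ and $0<b<1$, then $\sqrt{1-b}\,\Phi+\sqrt b\,Z$ determines $\Phi$ almost surely.
\end{enumerate}
\end{theorem}

In (i) the added function may depend on the field in any way. The statistic behind it is explicit. Fix a smooth $\varphi\ge0$ of integral one, supported in the unit disc, and put
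\begin{equation}\label{eq:A}
A(z_1,z_2,z_3)=\Bigl\{\frac{r_1+r_2+r_3}{2\sqrt{r_1r_2r_3}}\Bigr\}^{1/2},\qquad
\alpha=\int A\,\varphi^{\otimes3},\qquad \kappa=3G(\varphi,\varphi)-\alpha,
\end{equation}
where $r_1,r_2,r_3$ are the distances between the three points. The rescaled cube $\eps^{1/4}\Phi(\varphi_{x,\eps})^3$ converges to $\alpha\Phi$, whereas an added function enters the limit with coefficient $3G(\varphi,\varphi)$. The difference $\kappa$ is positive, which is a strict form of the inequality of Lebowitz (1974). A renormalised cube is also the statistic used by Hairer (2022) for $\Phi^4_3$.

The statistic remains optimal in order when the finest scales are hidden by noise.

\begin{proposition}[Detection through white noise]\label{prop:noise}
Let $\xi$ be white noise on $\R^2$, independent of the Ising field $\Phi$, and let $0\ne h\in C_c^\infty(\R^2)$. Let $\delta\to0$ and $t=t(\delta)\in(0,1]$. The total variation distance between the laws of $\Phi+\delta\xi$ and $\Phi+\delta\xi+th$ tends to $0$ if $t/\delta\to0$, and to $1$ if $t/\delta\to\infty$.
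\end{proposition}

The threshold has the same order as if $\Phi$ were absent. With the Gaussian field of covariance $G$ in place of $\Phi$, no amplitude $t\to0$ is detectable, even when $\delta=0$.

\section{Discussion}
The results are unconditional for the planar Ising field. For the three-dimensional and long-range Ising models they apply to any scaling limit satisfying Assumption~\ref{ass}, whose existence we do not address. If such a limit is not Gaussian, it has no ergodic Langevin dynamics. The proof of Theorem~\ref{thm:ising}(iv) shows that every Gaussian fraction occurs within the class. We do not know whether the limit of a single nearest-neighbour model in three dimensions could have a fraction strictly between zero and one.

Theorem~\ref{thm:dyn} does not exclude a scaling limit of Glauber dynamics. It shows that a non-trivial reversible Markov limit cannot satisfy \eqref{eq:langevin}. Noise rougher than white, such as that of conservative dynamics, is outside the theorem, as are non-reversible equations. Finally, the proof of the splitting uses the full M\"obius group, and we leave open whether translation and scale invariance would suffice.

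\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Albeverio, S. and R\"ockner, M. (1990). Classical Dirichlet forms on topological vector spaces: closability and a Cameron--Martin formula. \emph{J. Funct. Anal.} 88.
\item Barashkov, N. and Gubinelli, M. (2021). The $\Phi^4_3$ measure via Girsanov's theorem. \emph{Electron. J. Probab.} 26.
\item Bogachev, V. I. (1998). \emph{Gaussian Measures}. American Mathematical Society.
\item Bowditch, A. and Sun, R. (2022). The two-dimensional continuum random field Ising model. \emph{Ann. Probab.} 50.
\item Buchholz, D. and Fredenhagen, K. (1977). Dilations and interaction. \emph{J. Math. Phys.} 18.
\item Camia, F., Garban, C. and Newman, C. M. (2015). Planar Ising magnetization field I. Uniqueness of the critical scaling limit. \emph{Ann. Probab.} 43.
\item Chelkak, D., Hongler, C. and Izyurov, K. (2015). Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181.
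\item \v Coupek, P., K\v r\'i\v z, P. and Maslowski, B. (2025). Parameter estimation and singularity of laws on the path space for SDEs driven by Rosenblatt processes. \emph{Stochastic Process. Appl.} 179.
\item Da Prato, G. and Debussche, A. (2003). Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31.
\item Dobrushin, R. L. and Major, P. (1979). Non-central limit theorems for non-linear functionals of Gaussian fields. \emph{Z. Wahrsch. Verw. Gebiete} 50.
\item Fr\"ohlich, J. (1977). Schwinger functions and their generating functionals II. \emph{Adv. Math.} 23.
\item Garban, C. and Kupiainen, A. (2025). Energy field of critical Ising model and examples of singular fields in QFT. Preprint.
\item Hairer, M. (2014). A theory of regularity structures. \emph{Invent. Math.} 198.
\item Hairer, M. (2022). $\Phi^4_3$ is orthogonal to GFF. Note.
\item Hohenberg, P. C. and Halperin, B. I. (1977). Theory of dynamic critical phenomena. \emph{Rev. Mod. Phys.} 49.
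\item Lebowitz, J. L. (1974). GHS and other inequalities. \emph{Comm. Math. Phys.} 35.
\item Lieb, E. H. and Loss, M. (2001). \emph{Analysis}, 2nd ed. American Mathematical Society.
\item Masaoka, R., Soejima, T. and Watanabe, H. (2025). Rigorous lower bound of the dynamical critical exponent of the Ising model. \emph{J. Stat. Phys.} 192.
\item Newman, C. M. (1975). Gaussian correlation inequalities for ferromagnets. \emph{Z. Wahrsch. Verw. Gebiete} 33.
\item Parisi, G. and Wu, Y.-S. (1981). Perturbation theory without gauge fixing. \emph{Sci. Sinica} 24.
\item Tudor, C. A. and Viens, F. G. (2009). Variations and estimators for self-similarity parameters via Malliavin calculus. \emph{Ann. Probab.} 37.
\item Zhu, R. and Zhu, X. (2018). Dirichlet form associated with the $\Phi^4_3$ model. \emph{Electron. J. Probab.} 23.
\end{list}
\normalsize

\appendix
\section{Additional Propositions}

\begin{proposition}[Local averages]\label{prop:local}
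Let Assumption~\ref{ass} hold and let $P$, $f$ and $W_\eps$ be as in \S\ref{sec:local}. As $\eps\to0$:
\begin{enumerate}
\item[(i)] $W_\eps(\Phi)$ is bounded in $L^2(\mu)$;
\item[(ii)] $W_\eps(\Phi+h)-W_\eps(\Phi)\to c(P)\int fh$ in $L^2(\mu)$ for every $h\in L^p(\R^d)$;
\item[(iii)] $DW_\eps(\Phi)\to c(P)f$ weakly in $L^2(\mu\otimes\dd y)$.
\end{enumerate}
If $c(P)=0$, every weak limit point of $W_\eps(\Phi)$ is rigid.
\end{proposition}

\begin{proposition}[Integration by parts]\label{prop:ibp}
Under Assumption~\ref{ass} there is a real constant $\theta$ such that, for every cylinder function $F$ and every $g\in C^\infty(\Sd)$,
\begin{equation}\label{eq:ibp}
\E\{F(\Phi)X(g)\}=\theta\,\E\langle DF(\Phi),Gg\rangle .
\end{equation}
\end{proposition}

\begin{proposition}[The Ising cube]\label{prop:cube}
The Ising field is the flat version of a field satisfying Assumption~\ref{ass} with $C=1$, and it is mixing under translations. In the notation of \eqref{eq:A}, $\kappa>0$. For $P(\omega)=\omega(\varphi)^3-\alpha\,\omega(\varphi)$,
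\begin{equation}\label{eq:cube}
\E W_\eps(\Phi)^2\le C_\varphi\,\eps^{7/4}\|f\|_2^2 .
\end{equation}
\end{proposition}

\section{Proofs}

\begin{proof}[Proposition~\ref{prop:local}]
By scale invariance, the processes $(\Phi^{x,\eps})_x$ and $(\Phi^{x/\eps,1})_x$ have the same law. Put $K_P(z)=\E\{P(\Phi)P(\Phi^{z,1})\}$. Since $P$ is odd, each pairing in (A2) joins a test function near $0$ to one near $z$. Hence $|K_P(z)|\le C(1+|z|)^{-2\Delta}$, and
\begin{equation}\label{eq:varW}
\E W_\eps(\Phi)^2=\eps^{-2\Delta}\iint f(x)f(y)K_P\{(y-x)/\eps\}\dd x\dd y\le CG(|f|,|f|).
\end{equation}
This is (i).

We next note that, for every local polynomial $Q$ and every $g\in L^1(\R^d)$,
\begin{equation}\label{eq:erg}
\int g(x)Q(\Phi^{x,\eps})\dd x\longrightarrow\E Q(\Phi)\int g\qquad\text{in }L^2(\mu).
\end{equation}
Indeed, the variance equals $\int|\hat g(k/\eps)|^2\rho(\dd k)$, where $\rho$ is the spectral measure of the centred process $Q(\Phi^{x,1})-\E Q(\Phi)$. By (A3), $\rho$ has no atom at zero. The Riemann--Lebesgue lemma and dominated convergence give \eqref{eq:erg}.

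For (ii), let $h_i^\eps(x)=\int h\,(\varphi_i)_{x,\eps}$. Then $h_i^\eps\to h\int\varphi_i$ in $L^p$. Since $d/p=\Delta$, H\"older's inequality gives
\[
\eps^\Delta\|h_i^\eps\|_\infty\le C\sup_x\|h\|_{L^p\{B(x,C\eps)\}}\longrightarrow0 .
\]
Adding $h$ shifts the $i$th argument of $P$ by $\eps^\Delta h_i^\eps(x)$. In the finite Taylor expansion of $W_\eps(\Phi+h)-W_\eps(\Phi)$, the terms of order $k\ge2$ therefore have $L^2(\mu)$ norm at most
\[
C\bigl(\eps^\Delta\max_i\|h_i^\eps\|_\infty\bigr)^{k-1}\int|f|\max_i|h_i^\eps|\longrightarrow0 .
\]
The first-order term is $\sum_i\int f(x)h_i^\eps(x)\,\partial_iP(\Phi^{x,\eps})\dd x$. By Minkowski's inequality we may replace $h_i^\eps$ by $h\int\varphi_i$, with an error tending to zero. Now \eqref{eq:erg} gives (ii).

For (iii), the gradient in flat coordinates is
\[
DW_\eps(\Phi)(y)=\sum_i\int f(x)\,\partial_iP(\Phi^{x,\eps})\,(\varphi_i)_{x,\eps}(y)\dd x .
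\]
Young's inequality bounds it in $L^2(\mu\otimes\dd y)$, uniformly in $\eps$. Its integral against $h\in C_c(\R^d)$ is the first-order term just considered. Products of such $h$ with elements of $L^2(\mu)$ span a dense subspace, which proves (iii). These gradients are supported in a fixed compact set, on which the flat and spherical $L^2$ norms are equivalent.

Finally, let $c(P)=0$, suppose that $W_{\eps_n}(\Phi)\to Z$ weakly, and fix a finite set $H\subset L^p$. Consider the linear space of tuples $((F(\Phi+h))_{h\in H},DF(\Phi))$ with $F$ a cylinder function. Its norm closure contains the tuple of $W_\eps$, by approximation with Riemann sums in $x$. A closed subspace is weakly closed, so by (ii) and (iii) the closure also contains $((Z)_{h\in H},0)$. This is \eqref{eq:rigid}.
\end{proof}

\begin{proof}[Proposition~\ref{prop:ibp}]
\emph{Step 1: covariance of $X$.}
For a M\"obius map $\psi$, composition with $\psi^*$ is unitary on $L^2(\mu)$ and preserves cylinder functions. Moreover $\psi^*$ preserves $L^p(\Sd)$, and $\psi_*$ is bounded on $L^2(\Sd)$. Hence $\mathcal N$ is invariant under the M\"obius group, and likewise under change of sign. The projection onto $\mathcal N$ commutes with these unitaries. It follows that $(\psi^*\Phi,\psi^*X)$ and $(-\Phi,-X)$ have the law of $(\Phi,X)$. Also,
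\begin{equation}\label{eq:Xbound}
\E X(g)^2\le G(g,g)\le C\|g\|_2^2 .
\end{equation}

\emph{Step 2: correlations with $X$ are smooth.}
Let $P$ be a polynomial in finitely many $\omega(f_i)$. By \eqref{eq:Xbound} there is $u_P\in L^2(\Sd)$ with $\E\{P(\Phi)X(g)\}=\int gu_P$. Let $V$ be the vector field of a one-parameter group of rotations. Differentiating the invariance of Step 1 gives
\[
\E\{P(\Phi)X(Vg)\}=-\E\{P_V(\Phi)X(g)\},\qquad P_V(\omega)=\sum_i\partial_iP(\omega)\,\omega(Vf_i).
\]
Since $P_V$ is again a polynomial, the identity can be iterated. All derivatives of $u_P$ along such vector fields are therefore in $L^2$. These vector fields span every tangent space, so $u_P$ is smooth.

\emph{Step 3: the value at the pole.}
Let $P$ be odd, with test functions vanishing near a point $N$, and use flat coordinates with pole $N$. In these coordinates $u_P$ becomes $v_P=|\pi'|^\Delta u_P\circ\pi$. By Step 2,
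\[
|v_P(y)|\le C|y|^{-2\Delta},\qquad |y|^{2\Delta}v_P(y)\longrightarrow2^\Delta u_P(N)\quad(|y|\to\infty).
\]
Invariance under translations and dilations, followed by dominated convergence, gives for $f,g\in C_c^\infty(\R^d)$
\[
\E\{W_\eps(\Phi)X(g)\}=\iint f(x)g(y)\,\eps^{-2\Delta}v_P\{(y-x)/\eps\}\dd x\dd y\longrightarrow2^\Delta u_P(N)\,G(f,g).
\]
If $c(P)=0$ the limit is zero, because $W_\eps(\Phi)$ is bounded, its weak limit points lie in $\mathcal N$, and $X(g)\perp\mathcal N$. The linear functional $P\mapsto2^\Delta u_P(N)$ thus vanishes on the kernel of $c$, so it equals $\theta c$ for some constant $\theta$. By rotation invariance $\theta$ does not depend on $N$.

Since $|\pi(y)-N|^2=4/(1+|y|^2)$, the flat constant function $1$ is $\pi^*\{2^\Delta G(\cdot,N)\}$. Hence $c(P)=2^\Delta\E\langle DP,G(\cdot,N)\rangle$, and
\[
u_P(N)=\theta\,\E\langle DP(\Phi),G(\cdot,N)\rangle .
\]
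Integrating over $N$ proves \eqref{eq:ibp} for odd polynomials whose test functions have supports disjoint from that of $g$.

\emph{Step 4: overlapping supports.}
Let $\chi$ be a smooth function on $\R$ with period one and mean one, supported in $(0,1/2)+\mathbb Z$. On $\Sd$ put $\chi_n(x)=\chi(nx_1)$ and $\chi'_n(x)=\chi(nx_1+1/2)$. These functions have disjoint supports, are uniformly bounded, and tend weakly to $1$ in $L^2(\Sd)$.

Apply Step 3 to the odd monomial $\prod_i\omega(\chi_nf_i)$ and to $\chi'_ng$. Since $G$ is compact, $\chi_nf_i\to f_i$ and $\chi'_ng\to g$ in the norm defined by $G$. Thus $\Phi(\chi_nf_i)\to\Phi(f_i)$ in every $L^q(\mu)$, $X(\chi'_ng)\to X(g)$ in $L^2(\mu)$, and $G(\chi_nf_i,\chi'_ng)\to G(f_i,g)$. This proves \eqref{eq:ibp} for all odd polynomials. For even polynomials both sides vanish by the sign symmetry of Step 1.

\emph{Step 5: cylinder functions.}
By (A2) we may sum the exponential series, so \eqref{eq:ibp} holds for $F=e^{i\omega(f)}$. Fourier inversion extends it to cylinder functions with $u\in C_c^\infty$. Truncation and mollification of $u$ extend it to all cylinder functions, since all moments are finite.
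\end{proof}

\begin{proof}[Theorem~\ref{thm:split}]
Fix test functions $f,g$ and $s\in\R$. Choose cylinder functions $F_n$ as in \eqref{eq:rigid} for $Z=R(f-sg)$. Apply \eqref{eq:ibp} to the real and imaginary parts of $\exp\{iF_n+is\,\omega(g)\}$, and let $n\to\infty$. Since $R(f-sg)+s\Phi(g)=R(f)+sX(g)$ and $DF_n\to0$, we obtain
\[
\E\bigl\{X(g)e^{iR(f)+isX(g)}\bigr\}=is\,\theta G(g,g)\,\E e^{iR(f)+isX(g)} .
\]
Thus $m(s)=\E e^{iR(f)+isX(g)}$ satisfies $m'(s)=-s\theta G(g,g)m(s)$, and
\[
\E e^{iR(f)+iX(g)}=e^{-\theta G(g,g)/2}\,\E e^{iR(f)} .
\]
As $f$ and $g$ are arbitrary, this proves (i). By \eqref{eq:Xbound}, $0\le\theta\le1$.

For (ii), Gaussian integration by parts, conditionally on $R'$, gives \eqref{eq:ibp} with $X'$ and $\theta'$ in place of $X$ and $\theta$. By \eqref{eq:rigid}, $X'(g)$ is then orthogonal to $\mathcal N$. Hence $\E X(g)X'(g)=\E\Phi(g)X'(g)=\theta'G(g,g)$, and
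\[
\E\{X(g)-X'(g)\}^2=(\theta-\theta')G(g,g).
\]
Both assertions follow.
\end{proof}

\begin{proof}[Theorem~\ref{thm:shift}]
If $h\notin\mathbb H$, there are test functions with $h(f_n)=1$ and $G(f_n,f_n)\le2^{-n}$. Then $\omega(f_n)\to0$ for $\mu$-almost every $\omega$, while $\omega(f_n)\to1$ for $\mu_h$-almost every $\omega$. The laws are singular.

Suppose that $h\in\mathbb H$ and $\theta>0$. The Cameron--Martin theorem (Bogachev, 1998, Thm.~2.4.5) shows that $X+h$ and $X$ have equivalent laws. By independence, so do $(R,X+h)$ and $(R,X)$, and therefore so do their sums.

Suppose that $h\in\mathbb H$ and $\theta=0$. Then $h\in L^p$, and every $\Phi(f)$ is rigid. Choose $f$ with $h(f)\ne0$, and take $F_n$ as in \eqref{eq:rigid} for $Z=\Phi(f)$ and $H=\{0,h\}$. Along a subsequence, $\omega(f)-F_n(\omega)$ converges $\mu$-almost surely to $0$ and $\mu_h$-almost surely to $h(f)$. The laws are again singular.
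\end{proof}

\begin{proof}[Theorem~\ref{thm:dyn}]
For $F\in L^2(\mu)$ let
\[
e_t(F)=\E\{F(\Phi_t)-F(\Phi_0)\}^2=2\langle F,(1-T_t)F\rangle,
\]
where $(T_t)$ is the transition semigroup. Each $T_t$ is a self-adjoint contraction, and $1-x^n\le n(1-x)$ on $[-1,1]$. Hence $e_t(F)\le ne_{t/n}(F)$, and
\begin{equation}\label{eq:subadd}
e_t(F)\le t\limsup_{s\to0}e_s(F)/s .
\end{equation}

Let $F=u\{\omega(f_1),\ldots,\omega(f_n)\}$, with $f_i\in C_c^\infty(\R^d)$ and $u\in C_c^1$. Write $\zeta_s$ for the vector of increments $\Phi_s(f_i)-\Phi_0(f_i)$, and $a$ for the gradient of $u$ at time zero. Then
\[
F(\Phi_s)-F(\Phi_0)=a\cdot\zeta_s+r_s|\zeta_s|,
\]
where $r_s$ is bounded and tends to zero in probability. The Burkholder--Davis--Gundy inequality gives $\E M_s(f_i)^4\le Cs^2$, and $B_s(f_i)^2/s\to0$ in $L^1$. Thus $|\zeta_s|^2/s$ is uniformly integrable along every sequence $s\to0$, and
\[
e_s(F)=\E\Bigl\{\sum_ia_iM_s(f_i)\Bigr\}^2+o(s)\le Ks\,\E\Bigl\|\sum_ia_if_i\Bigr\|^2_{L^2(\R^d)}+o(s).
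\]
For the inequality we condition on $\Phi_0$ and use \eqref{eq:langevin}, first for rational coefficients and then for all coefficients by continuity.

Since $|\pi'|\le2$ and $2\Delta<d$,
\[
\|\pi_*f\|^2_{L^2(\Sd)}=\int f^2|\pi'|^{2\Delta-d}\ge2^{2\Delta-d}\|f\|^2_{L^2(\R^d)} .
\]
Together with \eqref{eq:subadd}, this gives
\begin{equation}\label{eq:energy}
e_t(F)\le2^{d-2\Delta}Kt\,\E\|DF(\Phi)\|^2_{L^2(\Sd)} .
\end{equation}
The form $e_t$ is continuous on $L^2(\mu)$. Cutting off test functions near the pole and truncating $u$ therefore extends \eqref{eq:energy} to all cylinder functions. By \eqref{eq:rigid}, $e_t$ vanishes on $\mathcal N$. Applying this to $R(f)$ for a countable dense set of $f$ gives $R_t=R_0$ almost surely.

If $\theta<1$ and $f\ne0$, then $R(f)$ is a conserved quantity of variance $(1-\theta)G(f,f)>0$, so the dynamics is not ergodic. If $\theta=1$, then $\Phi=X$ is Gaussian. If $\theta=0$, then $\Phi=R$.
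\end{proof}

\begin{proof}[Proposition~\ref{prop:cube}]
\emph{Step 1: the hypotheses.}
Newman's inequality is (A2) with $C=1$. Transport the field to the sphere, and extend it by $L^2$ continuity to test functions that do not vanish near the pole. Both $\pi$ and the M\"obius maps satisfy
\[
|\psi(x)-\psi(y)|^2=|\psi'(x)|\,|\psi'(y)|\,|x-y|^2 .
\]
Since $\sum_{j\ne i}s_is_j=-1$, such a map multiplies \eqref{eq:chi} by $\prod_i|\psi'(z_i)|^{-1/8}$. The spherical moments are therefore given by \eqref{eq:chi} with chordal distances, and they are M\"obius covariant. By (A2) the moments determine the law, which proves (A1).

Split the points in \eqref{eq:chi} into two groups, $z=(z_i)$ and $x+w=(x+w_j)$, with signs $s$ and $s'$. Put $q=\sum s_i=-\sum s'_j$ and $\beta(z,s)=\prod_{i<j}|z_i-z_j|^{s_is_j/2}$. For $|z_i|,|w_j|\le1$ and $|x|\ge4$, the corresponding term of the sum is
\begin{equation}\label{eq:term}
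\beta(z,s)\beta(w,s')\,|x|^{-q^2/2}\Bigl\{1+\frac{q\,x\cdot(\sum s_iz_i+\sum s'_jw_j)}{2|x|^2}+O(|x|^{-2})\Bigr\},
\end{equation}
uniformly in $z$ and $w$. As $|x|\to\infty$ only $q=0$ survives, so $S$ factorises between the groups. Dominated convergence and scaling show that any two local polynomials decorrelate under translation. Polynomials are dense in $L^2(\mu)$ by (A2). The field is therefore mixing, and (A3) follows.

\emph{Step 2: positivity of $\kappa$.}
Order the distances as $r_1\le r_2\le r_3$. Since $r_3\le r_1+r_2$ and $r_2r_3\ge r_2^2$,
\[
A^2\le r_1^{-1/2}(1+r_1/r_2)\le r_1^{-1/2}+r_2^{-1/2}.
\]
Hence $A<r_1^{-1/4}+r_2^{-1/4}+r_3^{-1/4}$. Integrating against $\varphi^{\otimes3}$ gives $\alpha<3G(\varphi,\varphi)$.

\emph{Step 3: decay of correlations.}
Let each group have one or three points, and set $A=1$ for a single point. For a group of $2k+1$ points, with $k=0$ or $1$,
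\[
A(z)^2=2^{-k}\sum_{\sum s_i=1}\beta(z,s).
\]
Let $m(z)$ be the average of $\sum s_iz_i$ over these signs, with weights proportional to $\beta(z,s)$. Then $|m(z)|\le3$.

The terms \eqref{eq:term} with $q=1$ and $q=-1$ contribute equally. Terms with $|q|=3$ occur only when both groups have three points. Their relative contribution is uniformly $O(|x|^{-4})$, because
\[
\beta\{z,(1,1,1)\}\Big/\sum_{\sum s_i=1}\beta(z,s)=\frac{r_1r_2r_3}{r_1+r_2+r_3}\le4 .
\]
Summing and taking the square root, we obtain for large $|x|$, uniformly in $z$ and $w$,
\[
S(z,x+w)=A(z)A(w)|x|^{-1/4}\Bigl[1+\frac{x\cdot\{m(z)-m(w)\}}{4|x|^2}+O(|x|^{-2})\Bigr].
\]
Let $\lambda$ be the signed measure with density $\varphi^{\otimes3}$ on triples and $-\alpha\varphi$ on single points. Then
\[
K_P(x)=\iint S(z,x+w)\,\lambda(\dd z)\lambda(\dd w),\qquad \int A\dd\lambda=0,\qquad\int A\dd|\lambda|<\infty .
\]
Each of the explicit terms in the expansion contributes a product with a factor $\int A\dd\lambda$, and so vanishes. Hence $K_P(x)=O(|x|^{-9/4})$. Since $K_P$ is also bounded, it is integrable on $\R^2$. The identity in \eqref{eq:varW} and Young's inequality give \eqref{eq:cube} with $C_\varphi=\|K_P\|_1$.
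\end{proof}

\begin{proof}[Theorem~\ref{thm:ising}]
For (i), let $Y_\eps(x)=\omega^{x,\eps}(\varphi)$. Exhaust $U$ by relatively compact open sets $U_k$, and let $\mathcal F\subset C_c^\infty(U)$ be a countable set containing a dense subset of each $C_c^\infty(U_k)$. By \eqref{eq:cube}, \eqref{eq:erg} and a diagonal argument, there is a deterministic sequence $\eps\to0$ along which, almost surely for $\omega=\Phi|_U$,
\begin{gather*}
\eps^{-1/8}\int f(Y_\eps^3-\alpha Y_\eps)\to0,\qquad
\int fY_\eps^2\to G(\varphi,\varphi)\int f\qquad(f\in\mathcal F),\\
\limsup\int_{U_k}Y_\eps^4<\infty\qquad(k\ge1).
\end{gather*}
Let $\mathcal S$ be the Borel set of distributions with these properties. For $\omega\in\mathcal S$, the function $3Y_\eps^2-\alpha$ tends weakly to $\kappa$ in each $L^2(U_k)$.

Suppose that $\omega$ and $\omega+h$ lie in $\mathcal S$, with $h\in L^3_{\rm loc}(U)$. The functions $h^\eps(x)=h(\varphi_{x,\eps})$ converge to $h$ in $L^3_{\rm loc}$. The cubic statistics of $\omega+h$ and $\omega$ differ by
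\[
\int fh^\eps(3Y_\eps^2-\alpha)+3\eps^{1/8}\int f(h^\eps)^2Y_\eps+\eps^{1/4}\int f(h^\eps)^3 .
\]
The last two terms tend to zero by H\"older's inequality, and the first tends to $\kappa\int fh$. Both statistics tend to zero, so $\int fh=0$ for all $f\in\mathcal F$. Hence $h=0$.

For (ii), if $h\in L^3_{\rm loc}(U)$, then $\mathcal S$ and $\mathcal S+h$ are disjoint by (i). Otherwise $h\notin L^{16}(U)$, so by \eqref{eq:hls} the ratio $|h(f)|/G(f,f)^{1/2}$ is unbounded on $C_c^\infty(U)$. The first paragraph of the proof of Theorem~\ref{thm:shift} then gives singularity.

For (iii), take $h=Gf$ with $f\ne0$. This is a non-zero function in $\mathbb H$, and by (ii) its translate is singular. Theorem~\ref{thm:shift} forces $\theta=0$, and Theorem~\ref{thm:dyn} gives the remaining assertion.

For (iv), let $\Psi=\sqrt{1-b}\,\Phi+\sqrt b\,Z$. It satisfies (A1), and expanding its moments gives (A2) with $C=1$. It satisfies (A3) because the two summands are independent and mixing. By Theorem~\ref{thm:split}(ii), its Gaussian fraction $\theta_\Psi$ is at least $b$. Let $R_\Psi$ be its rigid part. Cancelling a Gaussian factor from the characteristic functional of $\Psi$ gives
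\[
\E e^{i\sqrt{1-b}\,\Phi(f)}=e^{-(\theta_\Psi-b)G(f,f)/2}\,\E e^{iR_\Psi(f)} .
\]
The Gaussian fraction of $\Phi$ is zero, so Theorem~\ref{thm:split}(ii) applied to $\Phi$ forces $\theta_\Psi=b$. The equality case for $\Psi$ now identifies $\sqrt b\,Z$ with the Gaussian part of $\Psi$, which is a measurable function of $\Psi$.
\end{proof}

\begin{proof}[Proposition~\ref{prop:noise}]
The distance is at most that between the laws of $\delta\xi$ and $\delta\xi+th$. By the Cameron--Martin formula this is at most $t\|h\|_2/\delta$, which proves the first assertion.

For the second, take $\eps=\delta^{8/7}$ and put
\[
Y(x)=\Phi^{x,\eps}(\varphi),\qquad \eta(x)=\eps^{1/8}\delta\,\xi(\varphi_{x,\eps}).
\]
The Gaussian field $\eta$ has variance $\|\varphi\|_2^2$, and its values at points more than $2\eps$ apart are independent. Let $Q(y)=y^3-(\alpha+3\|\varphi\|_2^2)y$. Then
\[
\E\{Q(Y+\eta)\mid\Phi\}=Y^3-\alpha Y,\qquad \E\{Q'(Y+\eta)\mid\Phi\}=3Y^2-\alpha .
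\]
In each case the difference from the conditional mean has variance independent of $\eps$, and is uncorrelated at distances above $2\eps$.

Define the statistic
\[
T(\omega)=\eps^{-1/8}\int h(x)\,Q\{\omega^{x,\eps}(\varphi)\}\dd x .
\]
By \eqref{eq:cube} and the preceding remark, $\E T(\Phi+\delta\xi)^2\le C\eps^{7/4}=C\delta^2$. Adding $th$ changes $T$ by
\[
t\int h\,h^\eps\,Q'(Y+\eta)+O_{L^2}(t^2\eps^{1/8})=t\bigl\{\kappa\|h\|_2^2+o_{L^2}(1)\bigr\},
\]
where $h^\eps(x)=h(\varphi_{x,\eps})$ and we used \eqref{eq:erg}. If $t/\delta\to\infty$, Chebyshev's inequality shows that the event $T>t\kappa\|h\|_2^2/2$ has probability tending to zero without the translation and to one with it.
\end{proof}

\end{document}
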